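\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}

\def\lra{\longrightarrow}
\def\ov#1{\overline{#1}}
\def\de{\delta}
\def\De{\Delta}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\Si{\Sigma}
\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\M{\mathfrak{M}}
\def\Mor{\mathrm{Mor}}
\def\Ob{\mathrm{Ob}}
\def\Pic{\mathrm{Pic}}
\def\Sym{\mathrm{Sym}}
\def\pf{{\it Proof: }}
\def\epf{\hfill$\square$}

\begin{document}

\title{Elliptic Curves of Every Degree\\ on General Fano Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the genus-one curves of any given degree $e\ge3$ on a general hypersurface of degree $3\le d\le n-2$ in~$\bP^n$ form an irreducible family of the expected dimension. We list all components of the space of maps from smooth genus-one curves and deduce an effective irreducibility statement in every genus.
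\end{abstract}

\tableofcontents

\section{Introduction}

Two of the first questions about the curves of a given degree and genus on a projective variety are how many families they form and how large these families are. For rational curves on a general complex hypersurface $X\subset\bP^n$ of degree~$d$, the answer is known in almost the entire Fano range. There is one family in each degree, and it has the dimension predicted by deformation theory. This was proved in~\cite{HRS} for $d$ up to about~$n/2$, in~\cite{BK} for $d$ up to about~$2n/3$, and by Riedl and Yang~\cite{RY} for $d\le n-2$.

Denote by $\M_1(X,e)$ the moduli stack of degree-$e$ maps from smooth genus-one curves to~$X$ and by $\Mor_e(C,X)$ the scheme of degree-$e$ maps from a fixed curve~$C$. An asterisk will indicate the open subset of maps that are birational onto their images. Our main result answers both questions in genus one, throughout the range of~\cite{RY}.

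\begin{thm}
\label{main_thm}
Suppose $3\le d\le n-2$ and $X\subset\bP^n$ is a general hypersurface of degree~$d$. For every $e\ge3$, the space $\M_1^*(X,e)$ is nonempty and irreducible, and
$$\dim\M_1^*(X,e)=e(n+1-d).$$
Its general element is an embedding $f$ with $H^1(f^*TX)=0$. For every smooth genus-one curve~$E$, each component of $\Mor_e^*(E,X)$ also has dimension $e(n+1-d)$.
\end{thm}

The word ``general'' refers to a single dense Zariski-open set of hypersurfaces, independent of $e$ and~$E$. Multiple covers have to be excluded from Theorem~\ref{main_thm}, because they can form additional components. If $k\ge2$ and $l\ge1$, let $\cN_{k,l}\subset\M_1(X,kl)$ be the set of compositions of a degree-$k$ map $E\lra\bP^1$ with a degree-$l$ map $\bP^1\lra X$ that is birational onto its image.

\begin{crl}
\label{main_crl}
With $X$ as in Theorem~\ref{main_thm} and $e\ge2$, the irreducible components of $\M_1(X,e)$ are the closure of $\M_1^*(X,e)$, if $e\ge3$, and the closures of the sets $\cN_{k,l}$ such that
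$$kl=e\qquad\hbox{and}\qquad \big(l(n+1-d)-2\big)(k-1)\le n-2.$$
The dimension of $\cN_{k,l}$ is $2k+l(n+1-d)+n-4$. In particular, $\M_1(X,e)$ is irreducible of dimension $e(n+1-d)$ for all $e\ge n$.
\end{crl}

\begin{center}
{\small
\begin{tabular}{||c|c|c|c|c|c|c|c|c|c||}
\hline\hline
$e$& 2& 3& 4& 5& 6& 7& 8& 9& $\ge10$\\
\hline
birational maps& & 9& 12& 15& 18& 21& 24& 27& $3e$\\
\hline
multiple covers& 13& 15& 16, 17& 19& 18, 19, 21& 23& 25& 27& \\
\hline\hline
\end{tabular}}
\end{center}

The table gives the dimensions of all components of $\M_1(X,e)$ for a general octic in~$\bP^{10}$. As it illustrates, the bound $e\ge n$ is sharp if $d=n-2$.

Elliptic curves on quadrics and on some other homogeneous spaces are treated in~\cite{PP}, and those on del Pezzo threefolds of degrees $4$ and~$5$ in~\cite{FO}. For hypersurfaces of arbitrary degree, the closest irreducibility result is due to Hase-Liu~\cite{H1}. It applies to every smooth hypersurface and in every genus, but requires $n>2^d(d-1)$. In genus one with $d\ge4$, it also requires $e>2^d(d-1)^2$. By~\cite{LRT}, non-free families of curves of sufficiently high degree come from accumulating maps. Such maps are ruled out in~\cite{H2} for general hypersurfaces with $d\le n/4+3/2$. Jovinelly, Lehmann, and Riedl~\cite{JLR} show that a general hypersurface with $d\le n-2$ has no accumulating subvarieties and derive structural results for curves of arbitrary genus. The distinguishing feature of Theorem~\ref{main_thm} is that it gives irreducibility and the exact dimension in {\it every} degree. This includes the degrees in which the curves do not cover~$X$ and those in which multiple covers form larger families.

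The genus-one case in turn controls all higher genera, with an explicit bound.

\begin{thm}
\label{genus_thm}
Suppose $X$ is as in Theorem~\ref{main_thm}, $C$ is any smooth projective curve of genus $g\ge1$, and
\begin{equation}\label{genus_e}
e\ge(2g+1)\,\frac{n(n-1)}{n-d}\,.
\end{equation}
Then $\Mor_e(C,X)$ is an irreducible normal local complete intersection of dimension $e(n+1-d)+(n-1)(1-g)$.
\end{thm}

For unspecified large~$e$, statements of this kind are the subject of~\cite{LRT} and~\cite{JLR}. What we add in Theorem~\ref{genus_thm} is the bound~\eqref{genus_e} and a proof that does not use Fujita invariants.

The proof of Theorem~\ref{main_thm} singles out one component in each degree, by starting from plane cubics and repeatedly attaching a line. For $e\le n+d-2$, we show that there are no others by means of an incidence correspondence, Castelnuovo's bound, and the regularity theorem of~\cite{GLP}. The last of these is used in the same way for rational curves of degree at most $d+2$; see~\cite{F} and~\cite{RY}. For higher~$e$, we argue inductively by Mori's bend-and-break, as is done in genus zero in~\cite{HRS}. The new difficulty is that the genus-one component of a broken curve may be contracted or multiply covered. Such curves move in families that are too large for the usual dimension count. We avoid them by choosing the degeneration in the space of quasimaps, where they form small strata, and then counting dimensions in the space of stable maps. Proposition~\ref{break_prp} records the two resulting inequalities.

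Section~\ref{back_sec} contains this proposition and the facts we need about rational curves. Theorem~\ref{main_thm} and Corollary~\ref{main_crl} are established in Section~\ref{one_sec}, and Theorem~\ref{genus_thm} in Section~\ref{genus_sec}.

Two Fano cases remain, $d=n-1$ and $d=n$. In both, covers of lines form families of more than the expected dimension in all high degrees and all positive genera. Thus, Theorem~\ref{genus_thm} and the last claim of Corollary~\ref{main_crl} do not extend to them. We do not know whether Theorem~\ref{main_thm} does.

\section{Background}
\label{back_sec}

\subsection{Notation}

We work over $\bC$, assume that $3\le d\le n-2$, and put
$$N=\dim X=n-1,\qquad r=n+1-d\ge3,\qquad V=H^0\big(\bP^n;\cO(d)\big).$$
Thus, $-K_X=\cO_X(r)$ and $N=r+d-2$. The Kontsevich stack of degree-$e$ stable maps from genus-$g$ curves with $k$ marked points is $\ov\M_{g,k}(X,e)$.

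We recall some deformation theory; see~\cite[Chapter~II]{K}. If $Z$ is smooth and projective, every component of the stack of genus-one stable maps to~$Z$ in a class $\beta\neq0$ has dimension at least $-K_Z\cdot\beta$. If $C$ is a smooth genus-$g$ curve, every component of $\Mor_e(C,X)$ has dimension at least $re+N(1-g)$. We call a map~$f$ to~$X$ {\it unobstructed} if $H^1(f^*TX)=0$ and {\it obstructed} otherwise. At an unobstructed map, these spaces are smooth and the bounds are attained. An unobstructed point of $\ov\M_{1,0}(X,e)$ therefore lies on a unique component, of dimension~$re$. The forgetful map to the stack of nodal curves is smooth at such a point. Hence the general element of this component has smooth domain, and the $j$-invariant of the domain is not constant.

\begin{lmm}
\label{galois_lmm}
Suppose $I\lra S$ is a finite-type morphism from an irreducible Deligne--Mumford stack to an irreducible variety with function field~$K$. If some irreducible component of $I_{\ov K}$ is preserved by $\mathrm{Gal}(\ov K/K)$, the general fiber of $I\lra S$ is irreducible.
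\end{lmm}

\pf Since $I_K$ is irreducible, the Galois group acts transitively on the components of~$I_{\ov K}$. Thus, $I_{\ov K}$ is irreducible, and so are the fibers over a dense open subset of~$S$.\epf

\subsection{Rational Curves}

For $m\ge1$ and $x\in X$, let $\cR_m(x)$ be the fiber over~$x$ of the evaluation map $\ov\M_{0,1}(X,m)\lra X$.

\begin{thm}[Riedl--Yang \cite{RY}]
\label{RY_thm}
If $X\subset\bP^n$ is a general hypersurface of degree $d\le n-2$, then for all $m\ge1$ the stack $\ov\M_{0,0}(X,m)$ is irreducible of dimension $rm+N-3$, and the evaluation map $\ov\M_{0,1}(X,m)\lra X$ is flat with fibers of dimension $rm-2$.
\end{thm}

Let $X^\circ\subset X$ be the dense open set of points~$x$ such that every line $\ell\subset X$ through~$x$ is free, i.e.~$H^1(\ell;TX|_\ell(-1))=0$. The scheme $\La_x$ of lines through~$x$ is cut out in $\bP T_xX$ by equations of degrees $2,\ldots,d$. Over~$X^\circ$, these schemes form a smooth family of relative dimension $r-2\ge1$. Thus, for $x\in X^\circ$, $\La_x$ is a smooth complete intersection of positive dimension. In particular, it is irreducible and spans $\bP T_xX$. If it is a curve, its genus is at least~$4$, since $d\ge3$.

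\begin{lmm}
\label{rat_lmm}
(1) For every $x\in X$, the maps with singular domain form a subset of $\cR_m(x)$ of dimension at most $rm-3$.\\
(2) There is a dense open subset $X_m\subset X^\circ$ such that $\cR_m(x)$ is irreducible for all $x\in X_m$.
\end{lmm}

Both statements are essentially contained in~\cite{HRS} and~\cite{RY}.

\pf (1) Suppose the component carrying the marked point has degree~$m_0$ and trees of degrees $m_1,\ldots,m_k\ge1$ are attached to it. This component, with its special points, depends on at most $rm_0-2+k$ parameters. This is also true if $m_0=0$, as $\dim\M_{0,k+1}=k-2$. The $i$th tree depends on $rm_i-2$ further parameters. The total is at most $rm-2-k$.

(2) By (1) and Theorem~\ref{RY_thm}, $\ov\M_{0,1}(X,m)$ is a flat family of generically irreducible curves over an irreducible base, and so is irreducible. Let $x$ be the geometric generic point of~$X$. The pointed degree-$m$ maps from~$\bP^1$ onto lines through~$x$ form an irreducible Galois-invariant family. They are free and thus are smooth points of~$\cR_m(x)$. Lemma~\ref{galois_lmm} applies to the unique component containing them.\epf

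\subsection{Limits of Maps from a Fixed Curve}

Let $C$ be a smooth projective curve of genus~$g$. We use two compactifications of $\Mor_e(C,X)$.

The first is the space $G_e$ of genus-$g$ stable maps to $C\times X$ that have degree~$1$ over~$C$ and degree~$e$ over~$X$. An element of~$G_e$ consists of a {\it handle} $f\in\Mor_{e-m}(C,X)$, distinct points $p_1,\ldots,p_k\in C$, and {\it tails}
$$T_i\in\cR_{m_i}\big(f(p_i)\big),\qquad\hbox{where}\quad m_i\ge1,\quad m_1+\ldots+m_k=m.$$
The tail $T_i$ is mapped into $\{p_i\}\times X$. If there is just one tail, we write this element as $f\cup_pT$. A {\it limit} of a subset $W\subset\Mor_e(C,X)$ is a point of its closure in~$G_e$.

The second is the projective scheme $Q_e$ of quasimaps. Let $F\in V$ be an equation of~$X$. A point of~$Q_e$ is a degree-$e$ line bundle~$L$ on~$C$ together with a nonzero tuple $s\in H^0(C;L)^{n+1}$, up to scale, such that $F(s)=0$. Separating $s$ into a map and its divisor of base points gives a stratification
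\begin{equation}\label{strata_e}
Q_e=\bigsqcup_{m=0}^e\Mor_{e-m}(C,X)\times\Sym^mC.
\end{equation}

\begin{prp}
\label{break_prp}
Suppose $W\subset\Mor_e(C,X)$ is closed and irreducible and $\dim W>N$. Then there exist $m\ge1$ and a closed irreducible subset $W'\subset\Mor_{e-m}(C,X)$, whose general element is the handle of a limit of~$W$, such that
\begin{align}
\label{break_e1}
\dim W'&\ge\dim W-rm,\\
\label{break_e2}
\dim W'&\ge\dim W-N-m.
\end{align}
If equality holds in~\eqref{break_e1}, then for a general $(f,p)\in W'\times C$ there is an irreducible component of $\cR_m(f(p))$ such that $f\cup_pT$ is a limit of~$W$ for every $T$ in this component.
\end{prp}

\pf (1) Let $W_Q$ be the closure of $W$ in~$Q_e$. If $W_Q=W$, some fiber of the evaluation map $W\lra X$ at a point $p\in C$ contains a complete irreducible curve~$S$. The map $S\times C\lra X$ contracts $S\times\{p\}$. By the rigidity lemma, it contracts every $S\times\{q\}$, which is impossible because the points of~$S$ are distinct maps. Thus, $W_Q\neq W$.

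Choose coordinates so that $[1,0,\ldots,0]\notin X$. The set of pairs $(s,p)\in W_Q\times C$ with $s(p)=0$ is then the zero set of the $N+1$ sections $s_1(p),\ldots,s_n(p)$ of a line bundle. Each of its components has dimension at least $\dim W-N$, and it projects onto $W_Q-W$ with finite fibers. Therefore, $W_Q-W$ has an irreducible component~$B$ with
\begin{equation}\label{B_e}
\dim B\ge\dim W-N.
\end{equation}
A dense open subset of $B$ lies in one stratum of~\eqref{strata_e}, with $m\ge1$. Let $W'$ be the closure of its projection to $\Mor_{e-m}(C,X)$. Since $\dim B\le\dim W'+m$, \eqref{B_e} gives~\eqref{break_e2}.

(2) Let $W_G$ be the closure of~$W$ in the coarse space of~$G_e$ and $\widetilde W$ its closure in $W_G\times W_Q$. We claim that if the first coordinate of a point of~$\widetilde W$ has handle~$f$ and tails of degrees~$m_i$ at~$p_i$, then the second is $(f,\sum m_ip_i)$. This is the usual contraction of stable maps to quasimaps; see~\cite{G} and~\cite{PR}.

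To check the claim, approach the point along a smooth pointed curve $(S,0)$ with $S-0$ mapping to~$W$. After a base change, we have a normal surface~$\mathcal{C}$ with a birational morphism $\sigma\!:\mathcal{C}\lra S\times C$ contracting the tails and a morphism $u\!:\mathcal{C}\lra X$. We also have a line bundle~$\cL$ on $S\times C$ with $n+1$ sections whose common zeros are isolated. The pulled-back sections generate
$$u^*\cO(1)=\sigma^*\cL\Big(-\sum Z_i\Big),$$
where $Z_i$ is an effective Cartier divisor supported on the $i$th tail. The degree of~$Z_i$ on this tail is~$-m_i$, and its degree on the entire central fiber is zero. Thus, $Z_i$ cuts out $m_ip_i$ on the handle, as claimed.

(3) By (2), the proper map $\widetilde W\lra W_G$ is bijective. The set $W_G-W$ has pure codimension one, since singular curves form a Cartier divisor in the stack of nodal curves. As $\widetilde W-W$ maps onto $W_Q-W$, some component~$\De$ of $\widetilde W-W$ maps onto~$B$. The handles of the general elements of~$\De$ are dense in~$W'$. If these elements have $k\ge1$ tails, Theorem~\ref{RY_thm} gives
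$$\dim W-1=\dim\De\le\dim W'+\sum_{i=1}^k\big(1+(rm_i-2)\big)=\dim W'+rm-k.$$
This implies~\eqref{break_e1}. In the case of equality, $k=1$ and $\De$ dominates $W'\times C$ with general fiber of dimension $rm-2$. For a general $(f,p)$, the closed set of tails~$T$ such that $f\cup_pT\in W_G$ then contains a component of $\cR_m(f(p))$.\epf

\section{Curves of Genus One}
\label{one_sec}

\subsection{Summary}

In Subsection~\ref{main_subs}, we construct an irreducible component $\cK_e$ of $\ov\M_{1,0}(X,e)$ for each $e\ge3$. Its general element is an unobstructed embedding of a smooth curve. The aim of this section is the following statement.

\begin{prp}
\label{one_prp}
If $X$ is general, $\M_1^*(X,e)\subset\cK_e$ for all $e\ge3$.
\end{prp}

Suppose this inclusion holds for a given~$e$. Then $\M_1^*(X,e)$ is irreducible of dimension~$re$ and $j$ is not constant on it, so that the fibers of~$j$ have dimension at most $re-1$. The fibers of the map from $\Mor_e^*(E,X)$ to the corresponding fiber of~$j$ are orbits of the one-dimensional group of automorphisms of~$E$. Therefore,
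\begin{equation}\label{fixedE_e}
\hbox{for every $E$, each component of $\Mor_e^*(E,X)$ has dimension $re$.}
\end{equation}
Theorem~\ref{main_thm} is thus a consequence of Proposition~\ref{one_prp}. We treat the degrees $e\le n+d-2$ in Subsection~\ref{low_subs} and the rest in Subsection~\ref{high_subs}. The second step places no further conditions on~$X$.

\subsection{The Main Component}
\label{main_subs}

The elements of $\M_1^*(X,3)$ are the smooth plane cubics contained in~$X$.

\begin{lmm}
\label{cubic_lmm}
If $X$ is general, $\M_1^*(X,3)$ is nonempty and irreducible. Its general element is unobstructed and meets~$X^\circ$.
\end{lmm}

\pf (1) The plane cubics $\Ga\subset\bP^n$ are parametrized by a $\bP^9$-bundle over the Grassmannian of planes. For each of them, $V$ maps onto the $3d$-dimensional space $H^0(\cO_\Ga(d))$. Thus,
$$J=\big\{(\Ga,[F])\!:F|_\Ga=0\big\}$$
is a smooth irreducible projective variety. Let $\pi\!:J\lra\bP V$ be the projection. If $\Ga$ is given by $c(x_0,x_1,x_2)=x_3=\ldots=x_n=0$, write
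$$F=c\,H(x_0,x_1,x_2)+\sum_{i=3}^nx_iH_i.$$
The restrictions of $H$ and $H_i$ to~$\Ga$ range over all of $H^0(\cO_\Ga(d-3))\oplus H^0(\cO_\Ga(d-1))^{n-2}$. The map~$\pi$ is smooth at $(\Ga,[F])$ if and only if
\begin{equation}\label{dF_e}
H^0\big(\cO_\Ga(3)\big)\oplus H^0\big(\cO_\Ga(1)\big)^{n-2}\lra H^0\big(\cO_\Ga(d)\big),\qquad
(a,b)\lra aH+\sum b_iH_i,
\end{equation}
is surjective.

(2) Fix an integral cubic~$\Ga$. For a nonzero functional $\xi$ on $H^0(\cO_\Ga(d))$, let
$$U_\xi=\big\{b\in H^0(\cO_\Ga(1))\!:\xi\big(b\cdot H^0(\cO_\Ga(d-1))\big)=0\big\}.$$
Its dimension is $0$, $1$, or~$2$. In these three cases, $[\xi]$ depends on at most $3d-1$, $4$, and $2$ parameters, respectively. Indeed, in the second case $\xi$ factors through the three-dimensional cokernel of multiplication by some $[b]\in\bP^2$, and in the third it is the evaluation at a point of the plane. The vanishing of~$\xi$ on all sums $\sum b_iH_i$ imposes $3(n-2)$, $2(n-2)$, and $n-2$ conditions, respectively, on the~$H_i$. Since $n-2\ge d\ge3$, there are more conditions than parameters in each case. The vanishing of~$\xi$ on all products~$aH$ imposes at least one condition on~$H$. We conclude that
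\begin{itemize}
\item[(a)] for a general $F$ vanishing on $\Ga$, the map $b\lra\sum b_iH_i$ is surjective;
\item[(b)] the map \eqref{dF_e} is surjective for $F$ outside a subset of codimension at least two.
\end{itemize}

(3) Non-integral cubics have codimension two in~$\bP^9$. By~(b), $\pi$ is smooth outside a subset of~$J$ of codimension at least two. In particular, it is surjective. Let $J\lra S\lra\bP V$ be its Stein factorization. Every prime divisor of the normal variety~$S$ is dominated by a prime divisor of~$J$, at the generic point of which $\pi$ is smooth. Thus, $S\lra\bP V$ is unramified in codimension one. By purity of the branch locus and simple connectivity of~$\bP V$, it is an isomorphism. The general fiber of~$\pi$ is therefore connected and smooth, and hence irreducible. It remains to verify the last claim of the lemma at a general point of~$J$.

(4) If $\Ga$ and $X$ are smooth, $H^1(T\bP^n|_\Ga)=0$ and $H^1(TX|_\Ga)$ is the cokernel of the map $H^0(T\bP^n|_\Ga)\lra H^0(\cO_\Ga(d))$. This map sends $\sum b_i\,\partial/\partial x_i$ to $\sum b_iH_i$. By~(a), the general cubic is unobstructed.

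(5) Fix a smooth cubic $\Ga$ and a point $x\in\Ga$. We show that $x\in X^\circ$ for a general $F$ vanishing on~$\Ga$. Since $H(x)\neq0$, no line through~$x$ in the plane of~$\Ga$ lies on~$X$. Given any other line~$\ell$ through~$x$, choose coordinates so that $x=[1,0,\ldots,0]$,
$$\ell=\{z_2=\ldots=z_n=0\},\qquad \Ga\subset\{z_1=z_4=\ldots=z_n=0\},$$
and $z_3$ vanishes on the tangent line to~$\Ga$ at~$x$. Modulo $(z_2,\ldots,z_n)^2$,
$$F=A(z_0,z_1)+\sum_{i=2}^nz_iA_i(z_0,z_1).$$
The ideal of~$\Ga$ is generated by $z_1,z_4,\ldots,z_n$ and a cubic congruent to~$z_0^2z_3$. Hence the binary forms $A,A_2,\ldots,A_n$ are subject only to $A(x)=A_2(x)=0$. The inclusion $\ell\subset X$ imposes $d$ conditions on~$A$. The line is then free unless $A_2,\ldots,A_n$ are annihilated by a nonzero functional on the $d$-dimensional space of binary forms of degree $d-1$. Evaluation at~$x$ imposes $n-2$ conditions on the~$A_i$, and any other functional imposes~$n-1$. Non-freeness thus imposes at least
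$$\min\big(n-2,(n-1)-(d-1)\big)=n-d$$
further conditions, for a total of~$n$. The lines through~$x$ depend on only $n-1$ parameters.\epf

We now define the components~$\cK_e$. Let $\cK_3$ be the closure of $\M_1^*(X,3)$. Suppose $\cK_e$ has been defined and its general element is unobstructed and meets~$X^\circ$. Consider the triples $(u,q,\ell)$ such that $u\in\cK_e$ is unobstructed, $q$ is a smooth point of the domain of~$u$ with $u(q)\in X^\circ$, and $\ell\in\La_{u(q)}$. The universal curve over~$\cK_e$ is irreducible, and the schemes~$\La_x$ form a smooth family with irreducible fibers over~$X^\circ$. Hence these triples form an irreducible family. Since $\ell$ is free, each stable map $u\cup_q\ell$ is unobstructed. All these maps therefore lie on the same component of $\ov\M_{1,0}(X,e+1)$, and on no other. We call it~$\cK_{e+1}$. Its general element is again unobstructed and meets~$X^\circ$.

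\begin{lmm}
\label{K_lmm}
(1) The general element of $\cK_e$ is an unobstructed embedding of a smooth curve.\\
(2) If $e\ge n$, the curves in $\cK_e$ cover~$X$.\\
(3) Suppose $f\in\cK_e$ is unobstructed and has smooth domain, $f(p)\in X_m$, and $T$ is a general element of $\cR_m(f(p))$. Then $f\cup_pT$ is an unobstructed point of~$\cK_{e+m}$.
\end{lmm}

\pf (1) This holds for $e=3$. Let $u\in\cK_e$ be an unobstructed embedding of a smooth curve~$E$ and $x=u(q)\in X^\circ$. The secant and tangent lines to $u(E)$ through~$x$ form an irreducible curve of geometric genus at most one, which cannot contain~$\La_x$. For a general $\ell\in\La_x$, the map $u\cup_q\ell$ is thus an embedding, and so are all nearby stable maps.

(2) The union $Y_e$ of the curves in~$\cK_e$ is closed and irreducible, and $\dim Y_3\ge2$. The variety $Y_{e+1}$ contains $Y_e$ and all lines through a general point $x\in Y_e$. These lines span~$T_xX$, so $Y_{e+1}=Y_e$ only if $Y_e=X$. Hence $\dim Y_e\ge\min(N,e-1)$.

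(3) Since $\cR_m(f(p))$ is irreducible, the tails $T$ such that $f\cup_pT$ is unobstructed form an irreducible open subset, if there are any. The corresponding maps lie on a single component of $\ov\M_{1,0}(X,e+m)$. A chain of $m$ lines that starts at~$f(p)$ and has all its nodes in~$X^\circ$ is such a tail. For this chain, $f\cup_pT\in\cK_{e+m}$ by construction.\epf

\subsection{Low Degrees}
\label{low_subs}

\begin{lmm}
\label{low_lmm}
If $3\le e\le n+d-2$, the following space is irreducible:
$$I_e=\big\{(f,F)\in\M_1^*(\bP^n,e)\times V\!:f^*F=0\big\}.$$
\end{lmm}

This lemma implies Proposition~\ref{one_prp} for $e\le n+d-2$. Indeed, the properties in Lemma~\ref{cubic_lmm} are constructible conditions on~$F$ and so hold for the geometric generic hypersurface. The construction of~$\cK_e$ and the proof of Lemma~\ref{K_lmm}(1) apply to this hypersurface without change. As the construction involves no choices, it produces a Galois-invariant component of the geometric generic fiber of $I_e\lra V$. By Lemma~\ref{galois_lmm}, $\M_1^*(X,e)$ is irreducible for a general~$X$. It contains a dense open subset of~$\cK_e$ and thus lies in~$\cK_e$.

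We use two facts about an integral degree-$e$ curve $\Ga$ spanning~$\bP^s$, with $s\ge2$. By Castelnuovo's argument \cite[Section~III.2]{ACGH}, the restrictions to~$\Ga$ of the forms of degree~$d$ span a space of dimension at least
\begin{equation}\label{cast_e}
1+\sum_{i=1}^d\min\big(e,\,i(s-1)+1\big).
\end{equation}
By \cite[Theorem~1.1]{GLP}, they span $H^0(\cO_\Ga(d))$ if $d\ge e+1-s$.

{\it Proof of Lemma~\ref{low_lmm}:} (1) The stack $P=\M_1^*(\bP^n,e)$ is smooth and irreducible. For $f\!:E\lra\bP^n$ in~$P$, put $L=f^*\cO(1)$ and let $c(f)$ be the dimension of the cokernel of $V\lra H^0(E;L^d)$. Since $I_e$ is the zero set of a section of a rank-$de$ bundle, each of its components has dimension at least
$$D=\dim P+\dim V-de.$$
Over the open set where $c(f)=0$, $I_e$ is a vector bundle of dimension~$D$. It is thus enough to show that for each $c\ge1$ the locus $\{c(f)=c\}$ has codimension greater than~$c$ in~$P$.

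(2) Let $P_s\subset P$ consist of the maps whose image spans a~$\bP^s$, and put $u=e-1-s\ge0$. Such a map is given by $n+1$ vectors in the $e$-dimensional space $H^0(E;L)$ that span a subspace of dimension $s+1$. Hence $P_s$ has codimension $(n-s)u$. By~\eqref{cast_e}, for all $f\in P_s$
\begin{equation}\label{corank_e}
c(f)\le u+\sum_{i=2}^da_i,\qquad\hbox{where}\quad
a_i=\max\big(0,\,e-1-i(s-1)\big).
\end{equation}
Note that $e-1-i(s-1)=u+1-(i-1)(s-1)$. If $u=0$, then $c(f)=0$. We assume from now on that $u\ge1$. Since $d\le n-2$, we also have $e-1\le2n-5$.

(3) If $s=2$, then $a_2=u$ and $a_i\le u-1$ for $i\ge3$. As $d\ge3$,
$$c(f)<du\le(n-2)u.$$
If $3\le s\le n-2$, then $a_i\le u-1$ for all $i\ge2$. Furthermore, $a_i=0$ for $i>n-s$, because
$$(n-s+1)(s-1)\ge2(n-2)>e-1.$$
Thus, $c(f)\le u+(n-s-1)(u-1)<(n-s)u$. In both cases, $c(f)$ is less than the codimension of~$P_s$.

(4) If $s\ge n-1$, then $2(s-1)>e-1$ and \eqref{corank_e} gives
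$$c(f)\le u\le2n-5-s<s-2.$$
Since $d\ge e+1-s$, $c(f)=0$ whenever $f$ is an embedding, by~\cite{GLP}. The bundle~$L$ is very ample, so the $(s+1)$-dimensional subspaces of $H^0(E;L)$ that fail to separate a given length-two subscheme of~$E$ have codimension~$s$ in the Grassmannian. The maps that are not embeddings therefore have codimension at least $s-2$ in~$P_s$.\epf

\subsection{High Degrees}
\label{high_subs}

Suppose $e\ge n+d-1=N+d$ and Proposition~\ref{one_prp} holds in all lower degrees. Since $(r-1)d-N=(r-2)(d-1)>0$,
\begin{equation}\label{high_e}
(r-1)e>rN.
\end{equation}

\begin{lmm}
\label{high_lmm}
Suppose $E$ is any smooth genus-one curve and $W$ is a component of $\Mor_e(E,X)$ that meets $\Mor_e^*(E,X)$. Let $m$ and $W'$ be as in Proposition~\ref{break_prp} and $e'=e-m$. Then the general element of~$W'$ is birational onto its image, and
$$\dim W=re,\qquad\dim W'=re',\qquad e'\ge n.$$
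\end{lmm}

\pf (1) Proposition~\ref{break_prp} applies, since $\dim W\ge re>N$. By \eqref{break_e1}, \eqref{break_e2}, and~\eqref{high_e},
\begin{equation}\label{two_e}
\dim W'\ge re'\qquad\hbox{and}\qquad
\dim W'-e'\ge(r-1)e-N>(r-1)N\ge2N.
\end{equation}
In particular, $e'\neq0$, as the constant maps form a family of dimension~$N$.

(2) Suppose the general element of~$W'$ has rational image. It is then a degree-$k$ cover, $k\ge2$, of a rational curve of degree~$l$, with $kl=e'$. Since $\dim\Mor_k(E,\bP^1)=2k$, Theorem~\ref{RY_thm} gives
\begin{equation}\label{cover_e}
\dim W'\le2k+rl+N-3=rkl+(N-1)-(rl-2)(k-1).
\end{equation}
By the first inequality in~\eqref{two_e}, the product of the positive integers $rl-2$ and $k-1$ is at most $N-1$. Their sum is thus at most~$N$. As $e'\ge k$,
$$\dim W'-e'\le(rl-2)+(k-1)+N\le2N.$$
This contradicts the second inequality in~\eqref{two_e}.

(3) The general element of $W'$ is therefore the quotient of~$E$ by a group of translations of some order $k\ge1$, followed by a map that is birational onto its image. There are finitely many such groups of a given order. By~\eqref{fixedE_e} in degree $e'/k$, $\dim W'\le re'/k$. From~\eqref{two_e}, we obtain $k=1$, $\dim W'=re'$, and $e'>N$. By~\eqref{break_e1}, $\dim W\le re$.\epf

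We can now complete the induction. Let $M$ be a component of $\M_1^*(X,e)$. Its dimension is at least~$re$. By Lemma~\ref{high_lmm}, the fibers of~$j$ on~$M$ have dimension at most $re-1$. Hence $j$ is not constant on~$M$.

For $n\le e'<e$, let $Z_{e'}\subset\M_1^*(X,e')$ be the closed set of maps that are obstructed or do not meet $X_{e-e'}$. By the inductive assumption and the first two parts of Lemma~\ref{K_lmm}, $\dim Z_{e'}<re'$. Thus, for all but finitely many curves~$E$, the preimage of each $Z_{e'}$ in $\Mor_{e'}(E,X)$ has dimension less than~$re'$. Choose $f_0\in M$ that lies on no other component and whose domain~$E$ is not one of these exceptions.

Let $W$ be a component of $\Mor_e(E,X)$ containing~$f_0$, and let $m$, $e'$, and $W'$ be as in Lemma~\ref{high_lmm}. Since $\dim W'=re'$, for a general $(f,p)\in W'\times E$ the map~$f$ is an unobstructed point of~$\cK_{e'}$ and $f(p)\in X_m$. Equality holds in~\eqref{break_e1} and $\cR_m(f(p))$ is irreducible, so $f\cup_pT$ is a limit of~$W$ for every $T\in\cR_m(f(p))$. By Lemma~\ref{K_lmm}(3), the closure of the image of~$W$ in $\ov\M_{1,0}(X,e)$ contains an unobstructed point of~$\cK_e$. This closure is irreducible, and $\cK_e$ is the only component through that point. Therefore $f_0\in\cK_e$ and $M\subset\cK_e$. This proves Proposition~\ref{one_prp}.

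\subsection{Multiple Covers}

{\it Proof of Corollary~\ref{main_crl}:} (1) The $a$-fold covers in $\ov\M_{0,0}(X,l)$ with smooth domain depend on at most $2a-2+rl/a+N-3$ parameters, which is less than $rl+N-3$ if $a\ge2$. The birational maps are thus dense in this irreducible space. The space $\M_1(\bP^1,k)$ is irreducible of dimension~$2k$. It follows that $\cN_{k,l}$ is irreducible of dimension $2k+rl+N-3$. By the identity in~\eqref{cover_e}, this is at least $rkl$ if and only if
\begin{equation}\label{kl_e}
(rl-2)(k-1)\le N-1.
\end{equation}

(2) Every element of $\M_1(X,e)$ lies in $\M_1^*(X,e)$, lies in some~$\cN_{k,l}$, or is an unramified cover of degree $k\ge2$ of an element of $\M_1^*(X,e/k)$. The maps of the last kind depend on at most $re/2$ parameters. Since each component of $\M_1(X,e)$ has dimension at least~$re$, it is one of those listed in the corollary.

(3) Conversely, the closure of the open set $\M_1^*(X,e)$ is a component if $e\ge3$. It has dimension~$re$ and so contains no $\cN_{k,l}$ satisfying~\eqref{kl_e}. Suppose $\cN_{k,l}$ lies in the closure of $\cN_{k',l'}$, with $k'\neq k$. A map in $\cN_{k',l'}$ is determined by a degree-$k'$ line bundle~$A$ on~$E$, a two-dimensional subspace $U\subset H^0(E;A)$, and a point of $\bP((\Sym^{l'}U)^{n+1})$. Over any family of curves~$E$, all such data form a proper family. Each datum defines a quasimap to~$\bP^n$, which has no base points only if $U$ has none. Hence every map in the closure of $\cN_{k',l'}$ in $\M_1(X,e)$ factors through a degree-$k'$ map to~$\bP^1$. The general element of $\M_1(\bP^1,k)$ must then factor in the same way. This is impossible, since $k'$ would be a proper divisor of~$k$ and such compositions depend on only $2k'+2k/k'-2<2k$ parameters.

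(4) Suppose $kl=e\ge n$. If $l=1$, the left-hand side of~\eqref{kl_e} is at least $e-1\ge N$. If $l\ge2$, it is at least $2l\cdot k/2=e$. Thus, \eqref{kl_e} has no solutions.\epf

\section{Curves of Higher Genus}
\label{genus_sec}

\subsection{Summary}

Fix a smooth projective curve $C$ of genus $g\ge1$, and let $\Ob_e\subset\Mor_e(C,X)$ be the closed set of obstructed maps. Theorem~\ref{genus_thm} rests on the following estimate.

\begin{prp}
\label{ob_prp}
If $X$ is as in Theorem~\ref{main_thm}, then for all $e\ge0$
$$\dim\Ob_e<\Big(r-\frac{r-1}{n}\Big)e+(g+2)N-1.$$
\end{prp}

{\it Proof of Theorem~\ref{genus_thm}:} (1) Put $\chi=re+N(1-g)$. Condition~\eqref{genus_e} says that $(r-1)e/n\ge(2g+1)N$. The coefficient of~$e$ in Proposition~\ref{ob_prp} is at least~$1$. Hence
$$\dim\Ob_{e-m}+m\le\chi-2\qquad\hbox{for}\quad0\le m\le e.$$
If $m\ge1$, the unobstructed maps of degree $e-m$ contribute to~\eqref{strata_e} a set of dimension at most $\chi-rm+m\le\chi-2$. Thus, the complement in~$Q_e$ of the smooth open set $\Mor_e(C,X)-\Ob_e$ has dimension at most $\chi-2$.

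(2) Since $e\ge2g-1$, the quasimaps to~$\bP^n$ form a projective bundle over $\Pic^eC$, with fibers of dimension $(n+1)(e+1-g)-1$. Inside it, $Q_e$ is the zero scheme of a section of a vector bundle of rank $de+1-g$. Every component of~$Q_e$ therefore has dimension at least~$\chi$. By~(1), $Q_e$ is a local complete intersection of pure dimension~$\chi$ and is regular in codimension one. By Serre's criterion, it is normal.

(3) Each fiber of $Q_e\lra\Pic^eC$ is cut out in a projective space by homogeneous equations. The dimension of this projective space exceeds the number of equations by $\chi-g\ge1$, so the fiber is nonempty and connected. It follows that $Q_e$ is connected. Being normal, it is irreducible. By~(1), $\Mor_e(C,X)$ is a dense open subscheme of~$Q_e$.\epf

\subsection{Dimension Counts}

We prove Proposition~\ref{ob_prp} by applying Proposition~\ref{break_prp} repeatedly. In genus zero, an inductive bend-and-break bound on the singular locus was obtained in unpublished work of Starr and Tian; see the introduction to~\cite{HM}. The next lemma, which is close in spirit to the absence of accumulating subvarieties in~\cite{JLR}, is where genus one enters.

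\begin{lmm}
\label{escape_lmm}
Suppose $Y\subsetneq X$ is closed, $y$ is a very general point of an irreducible component~$Y_0$ of~$Y$, and $m\ge1$. Then no irreducible component of $\cR_m(y)$ consists of maps into~$Y$.
\end{lmm}

\pf Suppose there is such a component. By Lemma~\ref{rat_lmm}(1), its general element has smooth domain and so maps into~$Y_0$. Let $Z\lra Y_0$ be a resolution of singularities. Since $y$ is very general, this map is an isomorphism over a neighborhood of~$y$, and every rational curve in~$Z$ through~$y$ is free; see \cite[II.3.11]{K}. A free pointed curve~$R$ through~$y$ moves in a family of dimension $-K_Z\cdot R-2$. Our curves depend on $rm-2$ parameters, so one of them lifts to a curve~$R$ with $-K_Z\cdot R\ge rm$.

Compose $R$ with a degree-$n$ map from a smooth genus-one curve to~$\bP^1$. The result moves in an irreducible family of genus-one stable maps to~$Z$ of dimension at least~$rmn$. The general member meets the locus where $Z\lra Y_0$ is an isomorphism and is thus determined by its composition with this map. Hence the maps into~$Y_0$ form a closed subset of $\M_1(X,mn)$ of dimension at least~$rmn$. By Corollary~\ref{main_crl}, this subset is all of $\M_1(X,mn)$. This contradicts Lemma~\ref{K_lmm}(2).\epf

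For a closed irreducible subset $W\subset\Mor_e(C,X)$, let
$$\de(W)=re+N-\dim W.$$
Denote by $\Si(W)\subset C\times X$ the closure of the union of the graphs of the elements of~$W$. It is irreducible.

\begin{lmm}
\label{sweep_lmm}
If $\Si(W)\neq C\times X$, then $n\,\de(W)\ge(r-1)e-N(N-1)$.
\end{lmm}

\pf (1) Starting with $W_0=W$, use Proposition~\ref{break_prp} to define $W_{i+1}=W_i'$ for as long as $\dim W_i>N$. The degrees $e_i$ decrease, so the process ends with some $W_t$ of dimension at most~$N$. Put $\de_i=\de(W_i)$ and $\Si_i=\Si(W_i)$. Then $\de_t\ge re_t\ge0$. The inequalities \eqref{break_e1} and~\eqref{break_e2} become
$$\de_{i+1}\le\de_i\qquad\hbox{and}\qquad(r-1)(e_i-e_{i+1})\le N+\de_i-\de_{i+1}.$$
Summing the second over~$i$, we find that
\begin{equation}\label{sum_e}
(r-1)e\le tN+\de_0.
\end{equation}

(2) The image of every limit of~$W_i$ lies in~$\Si_i$. In particular, $\Si_{i+1}\subset\Si_i$. Suppose $\de_{i+1}=\de_i$ and $\Si_{i+1}=\Si_i$. By the last claim of Proposition~\ref{break_prp}, for all $(p,y)$ in a dense open subset of~$\Si_i$ some component of $\cR_{e_i-e_{i+1}}(y)$ consists of maps into the fiber of~$\Si_i$ over~$p$. Each fiber of~$\Si_i$ is a proper closed subset of~$X$. This contradicts Lemma~\ref{escape_lmm}, applied to a component of a fiber that meets the open subset.

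Thus, either $\de_i$ or $\dim\Si_i$ drops at each step. Since $\de_t\ge0$ and $1\le\dim\Si_i\le N$, we have $t\le\de_0+N-1$. Substituting this into~\eqref{sum_e} gives the claim.\epf

{\it Proof of Proposition~\ref{ob_prp}:} Choose distinct points $p_1,\ldots,p_g\in C$ such that $H^0(C;\omega_C(-D))=0$, where $D=\sum p_i$. Let $W$ be a component of~$\Ob_e$. Let $W_0$ be a component, with the reduced structure, of a nonempty fiber of the evaluation map $W\lra X^g$ at these points. Then $\dim W_0\ge\dim W-gN$.

Suppose $\Si(W_0)=C\times X$. By generic smoothness, for a general $f\in W_0$ the sections in
$$T_fW_0\subset H^0\big(C;f^*TX(-D)\big)$$
generate $f^*TX$ at a general point of~$C$. Since $f$ is obstructed, Serre duality provides a nonzero homomorphism $f^*TX\lra\omega_C$. It sends these sections into $H^0(C;\omega_C(-D))=0$, which is impossible. Thus, Lemma~\ref{sweep_lmm} applies to~$W_0$ and gives $\de(W_0)>(r-1)e/n-(N-1)$. Therefore,
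$$\dim W\le re+N-\de(W_0)+gN<\Big(r-\frac{r-1}{n}\Big)e+(g+2)N-1,$$
as required.\epf

\end{document}
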